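\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{thmINTRO}{Theorem}
\renewcommand{\thethmINTRO}{\Alph{thmINTRO}}
\newtheorem{corINTRO}{Corollary}[thmINTRO]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lema}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{conv}{Convention}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\F{\mathcal{F}}
\def\cP{\mathcal{P}}
\def\B{\mathcal{B}}
\def\fh{\mathfrak{h}}
\def\fb{\mathfrak{b}}
\def\T{\mathsf{T}}
\def\E{\mathsf{E}}
\def\ev{\mathrm{ev}}
\def\pt{\mathrm{pt}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Hom}{Hom}

\title[Stein fillings of compound Du Val links]{Uniqueness of Stein fillings for links of compound Du Val singularities}
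\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Stein filling of the link of an isolated compound Du Val singularity is diffeomorphic to the Milnor fiber. We also prove that the contact structure of the link determines whether the singularity admits a small resolution, as well as the genus zero Gopakumar--Vafa invariants of such a resolution.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The link of an isolated hypersurface singularity is a contact manifold, and the Milnor fiber is a Stein filling of it. For Du Val surface singularities, Ohta and Ono \cite{OO} proved that there is no other minimal filling up to diffeomorphism. This paper concerns the threefold analogues of these singularities. They are the isolated compound Du Val (cDV) singularities or, equivalently, the Gorenstein terminal threefold singularities \cite{Reid}.

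The smooth topology of their links carries little information, but the contact topology carries much more. McLean \cite{McLean} showed that it detects terminality and smoothness. Evans and Lekili \cite[Conjecture 1.4]{EL} proposed that the existence of a small resolution can also be read off from the contact link, through the ranks of symplectic cohomology. Adaloglou, Pasquotto and Zanardini \cite{APZ} confirmed this for invertible $cA_n$ singularities, using mirror symmetry. They also found that, within this class, the contact link determines the Milnor number, and they suggested that this might be a first sign of the uniqueness of Milnor fillings in dimension three.

Uniqueness theorems for fillings are rare above real dimension four. The model is the Eliashberg--Floer--McDuff theorem for the standard sphere \cite{McDuff}. It has been extended to classes of subcritically and flexibly fillable manifolds \cite{BGZ,Zhou}, and to the unit cotangent bundles of tori \cite{BGM,GKZ} and of odd-dimensional spheres \cite{KO,BSZ}. The closest result to ours is that of Kwon and Oba \cite{KO}, who treat the unit cotangent bundle of $S^3$, which is the link of the node. For other cDV singularities, the first difficulty is to recover the middle Betti number of a filling from its boundary. For example, the links of $x_1^2+x_2^2+x_3^2+x_4^{2k}$ all have the same positive symplectic cohomology groups over $\C$ \cite[Section 1.2]{EL}, although the Milnor number is $2k-1$.

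\subsection{Description of the main results}

Our results apply to all isolated cDV singularities, of types $cA_n$, $cD_n$ and $cE_n$, quasihomogeneous or not.

\begin{thmINTRO}[= Theorem \ref{thm:unique}]\label{thmA}
Every Stein filling of the link of an isolated cDV singularity is diffeomorphic to its Milnor fiber.
\end{thmINTRO}

\begin{corINTRO}\label{corA}
Two isolated cDV singularities with contactomorphic links have diffeomorphic Milnor fibers. In particular, they have the same Milnor number.
\end{corINTRO}

Next, we attach to a singularity $X$ with link $Y$ a finite multiset $\B(X)$ of classes in $H_2(Y;\Q)$, taken up to sign (Definition \ref{def:nodal}). If $X$ has a small resolution, the multiplicities in $\B(X)$ are its genus zero Gopakumar--Vafa invariants.

\begin{thmINTRO}[= Theorem \ref{thm:small}]\label{thmB}
Let $X$ and $X'$ be isolated cDV singularities with contactomorphic links. Then every contactomorphism of the links carries $\B(X)$ to $\B(X')$. Moreover, $X$ admits a small resolution with $\ell$ exceptional curves if and only if $X'$ does.
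\end{thmINTRO}

Thus the contact link does detect small resolutions, as Evans and Lekili expected. We make no claim about their formula for the ranks of symplectic cohomology, which plays no role here.

\begin{rmk}
Theorem \ref{thmA} does not extend from terminal to canonical Gorenstein singularities. The cone over the sextic del Pezzo surface has two smoothings, whose Milnor fibers have $b_2=1$ and $b_2=2$.
\end{rmk}

The proofs use Gromov--Witten theory. We place the singularity on a projective threefold and replace a neighborhood of it by the unknown filling $W$. Since the link is index positive, the invariants with even insertions do not see $W$, in genus one as well as in genus zero. Getzler's relation \cite{Getzler} expresses a certain trace over the odd cohomology in terms of these invariants, and we show that this trace determines the Euler characteristic of $W$. A nontrivial character of $H_2(W)$ would give a second and different value for the same number. Hence $H_2(W)=0$.

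Several ideas come from earlier work. Index positivity is used to prove independence of the filling in \cite{Lazarev,Zhou,EL}. Our comparison of invariants follows Li and Ruan's treatment of conifold transitions \cite{LR}. Passing to a subquotient of a limit of quantum cohomology is due to Iritani and Xiao \cite{IX}, in genus zero. Nodal curves give access to middle-dimensional cohomology in \cite{Hu,ABPZ}. Nodes whose exceptional curves are torsion classes appear in \cite{AM}.

\subsection{Organization of the paper}

Section \ref{sec:back} collects background and states two comparison lemmas. In Section \ref{sec:frame} we construct the closed manifolds and compare their potentials. Section \ref{sec:main} contains the two main formulas, and Section \ref{sec:app} deduces Theorems \ref{thmA} and \ref{thmB}. The comparison lemmas are proved in Appendix \ref{app:index}. A calculation on the del Pezzo surface of degree one is carried out in Appendix \ref{app:calc}.

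\section{Background}\label{sec:back}

\begin{conv}
Unless indicated, homology has integer coefficients and cohomology has complex coefficients. We write $e(\cdot)$ for the Euler characteristic. Contactomorphisms preserve coorientations.
\end{conv}

\subsection{Compound Du Val singularities and their nodal models}

Let $X$ be an isolated cDV singularity with link $Y$, Milnor fiber $F$ and Milnor number $\mu$. Then $Y$ is simply connected, its contact structure has $c_1=0$, and $F$ is homotopy equivalent to a bouquet of $\mu$ three-spheres.

A general function $\zeta$ presents $X$ as a one-parameter deformation of a Du Val singularity. Let $\Phi_X$ be the root system of the latter, $R_X\subset P_X$ the root and weight lattices, $G_X$ the Weyl group, and $\fh_X=\Hom(R_X,\C)$. Then $X$ is induced from the semiuniversal deformation by a germ $(\C,0)\to\fh_X/G_X$, with monodromy $w\in G_X$. The function $\zeta$ defines an open book on $Y$. Its page is the Du Val Milnor fiber, whose second homology is $R_X$, and its variation map is $w-1\colon P_X\to R_X$. Therefore
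\begin{equation}\label{eq:H2Y}
H_2(Y)=R_X/(w-1)P_X .
\end{equation}

Put $\ell=b_2(Y)=\dim\fh_X^w$, and let $\Phi_X^0$ be the set of roots which are torsion in $H_2(Y)$. The corresponding reflections generate the pointwise stabilizer $G^0_X$ of $\fh_X^w$. This group contains $w$, so the classifying germ lifts to $\fh_X/G_X^0$. Over $\fh_X/G_X^0$ there is a simultaneous partial resolution \cite{Pinkham,KM}. Its pull-back is a small $\Q$-factorialization $\tilde X\to X$, whose exceptional set is a tree of $\ell$ rational curves. Any two small $\Q$-factorializations are related by flops and have the same singularities \cite{Kollar}. So $X$ has a small resolution exactly when $\tilde X$ is smooth.

A general small perturbation of the lifted germ deforms $X$ to a threefold with only nodes. It deforms $\tilde X$ to a smooth threefold $Z$, which is a small resolution of those nodes. Inside a Milnor ball, $Z$ is obtained from the product of the page with a disc by attaching $3$-handles along vanishing cycles in $\Phi_X^0$. Hence $Z$ is simply connected, and $H_2(Y)\to H_2(Z)$ is onto with finite kernel. The exceptional curves of $Z$ represent roots outside $\Phi_X^0$.

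\begin{defi}\label{def:nodal}
We call $Z$, or any other small resolution of the same nodes, a \textbf{nodal model} of $X$. We denote by $\B(X)$ the multiset of classes of its exceptional curves in $H_2(Y;\Q)/\pm1$.
\end{defi}

The proof of Theorem \ref{thm:small} shows in particular that $\B(X)$ does not depend on the choices. When $\tilde X$ is smooth, its multiplicities are the genus zero Gopakumar--Vafa invariants \cite{BKL}. We have $e(Z)=1-\mu+2|\B(X)|$. Since $Z$ is a smoothing of $\tilde X$, we also have $e(Z)=1+\ell-\sum_p\mu(\tilde X,p)$. Thus
\begin{equation}\label{eq:defect}
\sum_{p\in\operatorname{Sing}\tilde X}\mu(\tilde X,p)=\mu+\ell-2|\B(X)| .
\end{equation}

\subsection{Quantum cohomology and Getzler's relation}

Closed symplectic manifolds $M$ of dimension at most six are semipositive, so their Gromov--Witten invariants are defined by Ruan and Tian \cite{RT}. These invariants are unchanged by deformation and satisfy the usual axioms. For projective manifolds they agree with the algebraic ones \cite{LT,Hirschi}. Given a character $\chi\colon H_2(M)\to U(1)$ and the class $\omega$ used to measure area, put
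\[
\F_g(t)=\sum_{A\in H_2(M)}\sum_{k\ge0}\frac{\chi(A)\,q^{\omega(A)}}{k!}\,\langle t^{\otimes k}\rangle_{g,A},\qquad t\in H^{\ev}(M).
\]
We write $(\,,)$ for the Poincar\'e pairing and $\circ$ for the associative quantum product at $t$. A vector written as a subscript denotes a derivative. Iterated subscripts denote the higher derivative tensors, so the vectors themselves are not differentiated.

For a constant vector $v$, put
\[
v_2=v\circ v,\qquad v_3=\partial_vv_2,\qquad v_4=\partial_v v_3,
\]
and define $\tilde v$ by $(\tilde v,a)=(\F_0)_{vvv_2a}$.

\begin{defi}
Let $\Lambda\subset H^{\ev}(M)$ be a linear subspace which contains $1$ and is closed under $\circ$ at each of its points. A \textbf{module} on $\Lambda$ is a series $U(t)$, $t\in\Lambda$, of endomorphisms of a finite-dimensional vector space, such that $U_1=\mathrm{id}$ and $U_aU_b=U_{a\circ b}$ for $a,b\in\Lambda$. Its \textbf{rank} is the dimension of that space. For $v\in\Lambda$ we set
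\[
\T(U)=\tr\left(4U_{vv_3}+U_{v_4}-6U_{vv}^2\right).
\]
\end{defi}

The Hessian of the genus zero potential makes $H^{\ev}(M)$ and $H^{\mathrm{odd}}(M)$ into modules, with $U_a=a\,\circ$. Getzler's relation \cite{Getzler}, in the form given in \cite{DZ}, reads
\begin{equation}\label{eq:Getzler}
24\,\E(\F_1)+\T(H^{\ev}(M))-\T(H^{\mathrm{odd}}(M))=0,
\end{equation}
where
\[
\E(f)=3f_{v_2v_2}-4f_{v,\,v\circ v_2}-f_{\tilde v}+2f_{v\circ v_3}.
\]
Since $v$ and $t$ are even, odd classes can only occur at non-separating nodes. This accounts for the supertrace in \eqref{eq:Getzler}.

\subsection{Two comparison lemmas}

A \textbf{cap} is a compact connected symplectic six-manifold $(C,\omega)$ whose boundary is concave and is a disjoint union of links of isolated cDV singularities. Any strong filling of the boundary can be glued to $C$, after rescaling it and inserting a piece of the symplectization. In both lemmas below, $g\le1$ and $\gamma$ is a list of classes dual to points or closed surfaces in the common part of the two manifolds.

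\begin{lema}\label{lem:neck}
Let $C$ be a cap, let $W_1$ and $W_2$ be strong fillings of its boundary, and put $M_i=C\cup W_i$. Suppose that $H_2(C)\to H_2(M_2)$ is injective. If $A\in H_2(C)$ and $\omega(A)>0$, then
\[
\langle\gamma\rangle^{M_1}_{g,A}=\sum_{A'}\langle\gamma\rangle^{M_2}_{g,A'},
\]
where $A'$ runs over the classes in $H_2(C)$ with the same image as $A$ in $H_2(M_1)$.
\end{lema}

\begin{lema}\label{lem:blow}
Let $M$ be a closed symplectic six-manifold which is K\"ahler near finitely many disjoint $(-1,-1)$-curves, and let $\hat M$ be its blow-up along them. Identify $H_2(M)$ with $H_2$ of the complement of the curves, and hence with a subgroup of $H_2(\hat M)$. If $A$ is not in the span of the classes of the curves, then $\langle\gamma\rangle^M_{g,A}=\langle\gamma\rangle^{\hat M}_{g,A}$.
\end{lema}

\section{The general framework}\label{sec:frame}

\subsection{Three families of surfaces}

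Choose a root system $\Phi$, of type $D_m$ with $m$ even or of type $E_8$, whose Dynkin diagram contains that of $\Phi_X$. Write $m$ for its rank, and define $R\subset P$, $G$ and $\fh$ as before. The semiuniversal deformation of type $\Phi$ is $\C^*$-equivariant and has base $\fh/G$. We compactify its fibers equivariantly in one of three ways.

\begin{itemize}
\item[(D)] Homogenize the conics
\[
x_1^2=x_3x_2^2+2a_0x_2+x_3^{m-1}+a_1x_3^{m-2}+\dots+a_{m-1}
\]
in $(x_1,x_2)$ with a variable $x_0$. Over $x_3=\infty$, use the coordinate $x_0'=x_3^{m/2-1}x_0$. The fiber there is the pair of lines $x_2^2+x_0'^2=0$, and we blow down one of them. The general member is a conic bundle with $m$ singular fibers $l_i+l_i'$. We denote the class of a conic by $c$.
\item[(E)] Take the Weierstrass completion of the $E_8$ family in $\P(1,1,2,3)$. The general member is a del Pezzo surface of degree one.
\item[($\tilde{\mathrm E}$)] Blow up the anticanonical base point in (E), with exceptional curve $E$. The general member is a rational elliptic surface.
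\end{itemize}

In each case all members are smooth at infinity, and after base change to $\fh$ there is an equivariant projective simultaneous resolution \cite{Slodowy}. Let $S$ be a general member and put $h=c_1(S)$. The vanishing cycles span $R\subset H_2(S)$. The orthogonal complement of $R$ in $H^2(S)$ is spanned by $\{h,c\}$, $\{h\}$ or $\{h,E\}$, respectively.

\subsection{Setting and notation}\label{sub:setting}

From now on, $W$ is one of the following:
\begin{enumerate}[(a)]
\item a Stein filling of $Y$;
\item a nodal model of a singularity $X'$, whose link has been identified with $Y$ by a contactomorphism.
\end{enumerate}
In both cases $W$ is simply connected and $H_2(Y)\to H_2(W)$ is onto. In case (a), this holds because $W$ is built on $Y$ from handles of index at least three. Let $K_X$ be the kernel of the surjection $R_X\to H_2(W)$.

Fix a homomorphism $\theta\colon R_X\to\R$ which is integral on $K_X$. Extend it to $R$ by zero on the remaining simple roots. We call $\theta$ \textbf{small and generic} if it comes from a class in $H^2(W;\R)$ which is injective on $H_2(W)/\text{torsion}$, and $|\theta|<1$ on $\Phi$. In case (b) we always choose $\theta$ in this way. Put
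\[
\Phi_\theta=\{\alpha\in\Phi:\theta(\alpha)\in\Z\},\qquad R_\theta=\Z\Phi_\theta,\qquad K=K_X+R_\theta\subset R,
\]
and let $G_\theta$ be the reflection group of $\Phi_\theta$.

\begin{lema}\label{lem:lift}
The monodromy $w$ lies in $G_\theta$.
\end{lema}

\begin{proof}
By \eqref{eq:H2Y}, we have $(w-1)P\subset(w-1)P_X\subset K_X$. So $w^{-1}\theta-\theta$ is integral on $P$, which means that it lies in the coroot lattice. Thus some element of the affine Weyl group with linear part $w$ fixes $\theta$. The stabilizer of a point in the affine Weyl group is generated by the reflections it contains, and their linear parts lie in $G_\theta$.
\end{proof}

The quotient $\fh/G_\theta$ is a vector space with a linear $\C^*$-action. Let $\Delta_0$ and $\Delta_1$ be the images in it of the hyperplanes of the roots in $\Phi_\theta$ and in $\Phi\setminus\Phi_\theta$, respectively. Twisting by $\mathcal O(k)$, with $k\gg0$, gives a vector bundle over $\P^1$ with fiber $\fh/G_\theta$. Each section $\varphi$ induces a projective threefold fibered over $\P^1$.

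We call $\varphi$ \emph{general} if it meets $\Delta_0\cup\Delta_1$ transversely, and only at images of points lying on exactly one root hyperplane. At such a point of $\Delta_0$, the map $\fh/G_\theta\to\fh/G$ is \'etale, so the threefold is smooth and has a Lefschetz critical point. At such a point of $\Delta_1$, the map $\fh\to\fh/G_\theta$ is \'etale, so the threefold has a node.

Choose $o\in\fh$ vanishing on exactly the roots in $\Phi_X$. By openness of versality and Lemma \ref{lem:lift}, $X$ is induced by a germ of a curve in $\fh/G_\theta$ through the image of $o$. We choose a path of sections $\varphi_s$, $0\le s\le1$, as follows.

\begin{enumerate}[(i)]
\item The section $\varphi_0$ agrees with this germ to high order at $0\in\P^1$, and is general elsewhere. By finite determinacy, its threefold has the singularity $X$.
\item Every root in $\Phi_\theta$ is the vanishing cycle of some Lefschetz critical point of $\varphi_0$. To arrange this, use Runge approximation on a disc away from $0$. There, make $\varphi_0$ close to the image of a disc in $\fh$ which crosses all root hyperplanes.
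\item The section $\varphi_1$ is the image of a general section of $\fh\otimes\mathcal O(k)$.
\item For $0<s<1$, the section $\varphi_s$ is general.
\end{enumerate}

The points of $\varphi_s^{-1}(\Delta_1)$ move continuously with $s$. We call the corresponding nodes \textbf{near} if they converge to the singular point of $X$ as $s\to0$, and \textbf{far} otherwise. The number $N$ of near nodes is the local intersection number of $\varphi_0$ with $\Delta_1$ at $0$. Hence
\begin{equation}\label{eq:N}
N=0\iff\Phi_X\subset\Phi_\theta .
\end{equation}

Let $X_s$ be the threefold of $\varphi_s$ with its far nodes blown up. Let $E_j\cong\P^1\times\P^1$ be the exceptional divisors, and let $X_s^\circ$ be the smooth locus of $X_s$. We polarize the $X_s$ by a class $\omega$, obtained from a polarization of the ambient family by subtracting a small multiple of $\sum E_j$. This class vanishes on $R$. We will compare two closed manifolds.

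\smallskip
\emph{The manifold $M'$.} This is the projective small resolution of $X_1$ given by the simultaneous resolution. Its exceptional curves are $(-1,-1)$-curves whose classes $\beta$ are roots. Of these, $N$ come from the near nodes and have $\beta\notin\Phi_\theta$. The other $N_0$ lie over $\Delta_0$ and have $\beta\in\Phi_\theta$, and every root of $\Phi_\theta$ occurs among them up to sign. Sums over $\beta$ always run over these curves.

\smallskip
\emph{The manifold $M_W$.} Let $C$ be the cap obtained from $X_0$ by removing a small ball around its singular point, and put $M_W=C\cup W$. In case (a) this is a symplectic manifold. In case (b) we first glue in the nodal deformation of $X'$. By Lemma \ref{lem:top}(iii) below, $\theta$ extends to a class on $M_W$, which is nonzero on every exceptional curve of $W$. Resolve each node so that this class is positive on the curve, and represent it by a closed form $\eta$ which is K\"ahler near the curves. Then $\omega+\varepsilon\eta$ is symplectic for small $\varepsilon>0$, as in \cite{STY}.

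\begin{lema}\label{lem:top}
Put $L=H_2(M')\cong H^4(M';\Z)$. Let $R^\perp\subset K^\perp\subset H^{\ev}(M')$ be the orthogonal complements of $R$ and $K$.
\begin{enumerate}[(i)]
\item $H^{\mathrm{odd}}(M')=0$, and $L=H_2(S)\oplus\Z\sigma\oplus\bigoplus_j\Z\rho_j$. Here $\sigma$ has degree one over $\P^1$ and $\rho_j$ is a ruling of $E_j$.
\item $H_1(C)=0$, and $H_2(C)=H_2(X_s^\circ)=L/R_\theta$ for $0<s<1$.
\item $H_1(M_W)=0$ and $H_2(M_W)=L/K$. Hence $H^{\ev}(M_W)=K^\perp/K_\C$.
\item Let $a\in R^\perp$ and $b,b'\in K^\perp$ have degree two. Then $\int abb'$ and $\int a\,c_2$ take the same values on $M'$ and on $M_W$.
\end{enumerate}
\end{lema}

\begin{proof}
(i) The manifold $M'$ is the blow-up of a smooth $S$-bundle over $\P^1$ along disjoint rational curves.

(ii) Removing curves does not change $H_1$ or $H_2$, so $H_1(X_1^\circ)=0$ and $H_2(X_1^\circ)=L$. We obtain $X_s^\circ$ from $X_1^\circ$ by gluing in $N_0$ copies of $T^*S^3$. This kills exactly $R_\theta$.

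For small $s$, write $X_s^\circ=C\cup_YF_s^\circ$. A small resolution of the part of $X_s$ inside the ball is obtained from the product of the page with a disc by attaching $3$-handles. So $F_s^\circ$ is simply connected and $R_X$ surjects onto $H_2(F_s^\circ)$. By Mayer--Vietoris, $H_1(C)=0$ and $H_2(C)\to H_2(X_s^\circ)$ is onto, with kernel in the image of $R_X$. An element of $R_X$ which dies in $L/R_\theta$ lies in $R_\theta$. It therefore already dies in $C$, by condition (ii) on $\varphi_0$.

(iii) This follows from Mayer--Vietoris and Poincar\'e duality.

(iv) The links of all singular points of the $X_s$ are simply connected, and their second homology is generated by roots. So $a$ has a unique compactly supported lift to the interior of $C$, to $X_s^\circ$ and to $X_1^\circ$. These lifts are compatible with the open embeddings of the first and third spaces into the second. Both integrals can thus be computed on $X_s^\circ$.
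\end{proof}

\subsection{Comparing the potentials}

Let $f$ be the class of a fiber over $\P^1$. In cases (E) and ($\tilde{\mathrm E}$), put $\kappa=f$. In case (D) the threefolds map to a Hirzebruch surface, and we let $\kappa-f$ be the pull-back of a very ample class. We call a curve class $A$ \textbf{vertical} if $\kappa\cdot A=0$.

The classes $f$ and $\kappa-f$ are nef, and they are represented by effective divisors in $C$. Give $M_W$ a tame almost complex structure which is the given complex structure on $C$. Positivity of intersections has two consequences, on $M_W$ as well as on $M'$.
\begin{itemize}
\item Every holomorphic curve has $\kappa\cdot A\geq f\cdot A\ge0$. So associativity and \eqref{eq:Getzler} remain valid when the non-vertical classes are discarded.
\item A connected vertical curve which meets a fiber contained in $C$ lies in that fiber.
\end{itemize}

\begin{conv}
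Fix a character $\chi\colon L/K\to U(1)$. We write $\F'_g$, $\F_g^W$ and $\F^S$ for the potentials of $M'$, $M_W$ and $S$, the last one in genus zero. They are summed over vertical classes only, with weights $\chi(A)q^{\omega(A)}$.
\end{conv}

Let $i\colon S\to M'$ be a general fiber and put $r=i^*$. Vertical curves meeting $S$ lie in $S$, whose normal bundle is trivial. So
\begin{equation}\label{eq:restrict}
(\F_0')_{i_*b}(t)=\F^S_b(r(t))\qquad\text{for all } b\in H^*(S).
\end{equation}
In particular, $r$ is a homomorphism for the quantum products.

\begin{prop}\label{prop:compare}
There are series $\cP_0$ and $\cP_1$ in $q$, whose coefficients are entire functions on $H^{\ev}(M')$, such that
\begin{align*}
\F_0'&=\cP_0+\sum_\beta\Li_3\big(\chi(\beta)e^{t\cdot\beta}\big),\\
\F_1'&=\cP_1-\frac1{12}\sum_\beta\log\big(1-\chi(\beta)e^{t\cdot\beta}\big).
\end{align*}
On $K^\perp$ we have
\[
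\F_0^W=\cP_0+Q+\sum_{\beta'}\Li_3\big(\chi(\beta')e^{t\cdot\beta'}\big),
\]
where $Q$ is a cubic form in $t|_R$ and $\beta'$ runs over the exceptional curves of $W$. In case (a) there are no such curves, and $\F_1^W=\cP_1$ on $R^\perp$.
\end{prop}

\begin{proof}
We first show that, for $A\in L/K$ with $\omega(A)>0$ and insertions of degrees four and six,
\begin{equation}\label{eq:sum}
\langle\gamma\rangle_{g,A}^{M_W}=\sum_{A'\in L,\ A'\mapsto A}\langle\gamma\rangle^{M'}_{g,A'} .
\end{equation}
For $0<s\le1$, let $\hat X_s$ be the blow-up of all nodes of $X_s$. The map $H_2(X_s^\circ)\to H_2(\hat X_s)$ is injective, and the $\hat X_s$ with $s<1$ are deformation equivalent. We make three comparisons.
\begin{itemize}
\item By Lemma \ref{lem:blow}, $M'$ and $\hat X_1$ have the same invariants in the classes of $L$ with positive area.
\item Apply Lemma \ref{lem:neck} to the complement of small balls around the nodes of $X_1$. It shows that the invariants of $\hat X_s$ in classes of $L/R_\theta$ are the sums of those of $\hat X_1$ over cosets of $R_\theta$.
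\item Apply Lemma \ref{lem:neck} to $C$. It shows that the invariants of $M_W$ are the sums of those of $\hat X_s$ over cosets of $K/R_\theta$. In case (b), we first use Lemma \ref{lem:blow} to replace $W$ by its blow-up along the exceptional curves, which is a strong filling.
\end{itemize}
This proves \eqref{eq:sum}. The divisor and unit axioms extend it to all insertions in $K^\perp$. By Gromov compactness on $\hat X_1$, only finitely many classes $A'$ of each positive area contribute, so the corresponding coefficients are entire.

The nonconstant curves with $\omega(A)=0$ are the covers of exceptional curves. The covers of degree $d$ contribute $1/d^3$ in genus zero and $1/(12d)$ in genus one \cite{GrP}. This gives the terms with $\Li_3$ and $\log$. The contributions of constant maps are compared by Lemma \ref{lem:top}(iv).
\end{proof}

The sums over $d$ converge on a nonempty open set, so identities among the derivatives of these potentials extend meromorphically. Since $\F_0^W$ is a function on $K^\perp/K_\C$, we also obtain
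\begin{equation}\label{eq:vanish}
(\cP_0)_\alpha=0\quad\text{on }K^\perp,\qquad\text{for every }\alpha\in K\subset H^4(M').
\end{equation}

\section{The main formulas}\label{sec:main}

\subsection{The genus zero formula}

Here we use the family (D) or ($\tilde{\mathrm E}$), and $\chi=1$.

\begin{thm}\label{thm:zero}
Let $\theta$ be small and generic. Then the classes of the $N$ near nodes and the classes of the exceptional curves of $W$ form the same multiset in $H_2(W;\Q)/\pm1$.
\end{thm}

\begin{proof}
By the choice of $\theta$, the lattice $K$ has finite index in $\ker\theta$. Hence $\fb:=\Hom(R/K,\C)$ equals $H^2(W)$, and $\theta$ lies in no proper rational subspace of $\fb$.

Let $t\in K^\perp$. For $a,b\in K^\perp$, the terms of $\F_0'$ with $\beta\in\Phi_\theta$ do not contribute to $a\circ b$. By \eqref{eq:vanish}, the product $a\circ b$ lies in $K^\perp$, and $K_\C$ is an ideal. So $M'$ induces an associative product on $K^\perp/K_\C$, whose potential is $\cP_0+\sum_{\beta\notin\Phi_\theta}\Li_3(e^{t\cdot\beta})$. The manifold $M_W$ gives a second associative product. The difference of the two potentials is the function
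\[
\Theta=\sum_{\beta\notin\Phi_\theta}\Li_3(e^{t\cdot\beta})-\sum_{\beta'}\Li_3(e^{t\cdot\beta'})-Q
\]
of $t|_R\in\fb$. We claim that its third derivative $\Theta'''$ vanishes.

The elements $a$ with $\Theta'''(a,\cdot,\cdot)=0$ are those whose two multiplication operators agree. By associativity they form a subalgebra, which contains $c_1(M')\in R^\perp$. Since $r$ is a homomorphism, the kernel of $\Theta'''$ in $\fb$ contains every $q$-coefficient of the restriction to $R$ of every quantum power of $h$. We show that these vectors span $\fb$, for $t$ of degree two with $t|_R$ in a nonempty open subset of $\fb_\R$. The claim then follows by analytic continuation. We identify $\fh$ with $R_\C$ using the Euclidean norm $|\alpha|^2=-\alpha\cdot\alpha$.

\smallskip
\emph{Case} (D). The vertical classes of $S$ with nonzero invariants are $l_i$, $l_i'$ and $c$, and each has invariant $1$. The vectors $\varepsilon_i=(l_i-l_i')/2$ form an orthonormal basis of $R_\R$. Put $t_i=t\cdot\varepsilon_i$ and $\lambda=q^{\omega(c)/2}e^{t\cdot c/2}$. Modulo the ideal spanned by $c$ and $\pt$,
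\[
h\circ h=4\lambda^2+2\lambda\sum_i\sinh(t_i)\,\varepsilon_i,\qquad h\circ\varepsilon_i=-2\lambda\cosh(t_i)\,\varepsilon_i .
\]
So the kernel contains $\sum_i\cosh^j(t_i)\sinh(t_i)\,\varepsilon_i$ for all $j\ge0$. By the Vandermonde determinant, these vectors span the subspace cut out by those equations $t_i=\pm t_{i'}$ and $t_i=0$ which $t$ satisfies. For general $t|_R\in\fb_\R$, this subspace contains $\fb$.

\smallskip
\emph{Case} ($\tilde{\mathrm E}$). The classes with $h\cdot A=1$ are $A=E+jh+\alpha$, with $j\in\Z$ and $\alpha\in R$. Their invariants $n_A$ vanish when $|\alpha|^2>2j$, by adjunction. Otherwise they are coefficients of $\prod_{d\ge1}(1-z^d)^{-12}$ by \cite{BL}, and so they are positive. From $h\circ h$ we see that the kernel contains the vectors
\[
\xi_j(t)=\sum_{|\alpha|^2\le2j}n_{E+jh+\alpha}\,e^{t\cdot\alpha}\,\alpha\in\fb .
\]
Take $t|_R=s\theta$ and let $s\to+\infty$. For large $j$, the direction of $\xi_j$ tends to that of $\bar\alpha_j$, the orthogonal projection to $\fb$ of a lattice vector maximizing $\theta$ on the ball $|\alpha|^2\le2j$. As $j\to\infty$, the direction of $\bar\alpha_j$ tends to that of $\theta$. The $\bar\alpha_j$ therefore span a rational subspace containing $\theta$, which must be $\fb$. Hence finitely many $\xi_j$ span $\fb$ near $s\theta$, for large $s$. This proves the claim.

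\smallskip
Finally, evaluate $\Theta'''(\theta,\theta,\theta)$ at $s\theta$. A class on which $\theta$ takes the value $b\ne0$ contributes $b^3e^{sb}/(1-e^{sb})$. This function has its poles at $2\pi i\Z/b$, and it changes by a constant when $b$ is replaced by $-b$. Suppose that some value of $|b|$ had different multiplicities in the two sums. The largest such value would produce a pole at $2\pi i/|b|$, contradicting the claim. Since $\theta$ is injective on $H_2(W)/\text{torsion}$, the theorem follows.
\end{proof}

\subsection{The genus one formula}

Here we use the family (D) or (E). Let $\Lambda\subset H^*(S)$ be the orthogonal complement of $R$. Let $t_0$ and $p$ be the coordinates along $1$ and $\pt$. We call a module on $\Lambda$ \textbf{homogeneous} if $U-t_0$ is a sum of terms $e^{t\cdot A}p^{h\cdot A-1}$ with constant matrix coefficients, weighted by $q^{\omega(A)}$, where $A\in H_2(S)$ and $h\cdot A\ge1$.

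Suppose that
\begin{equation}\label{eq:critical}
\F^S_\alpha=0\quad\text{on }\Lambda,\qquad\text{for all }\alpha\in R.
\end{equation}
Then, at points of $\Lambda$, multiplication by elements of $\Lambda$ preserves both $\Lambda$ and $R_\C$. The formula $(U\alpha,\alpha')=\F^S_{\alpha\alpha'}$ makes $R_\C$ into a homogeneous module of rank $m$. The next proposition says that $\T$ remembers ranks.

\begin{prop}\label{prop:rank}
Assume \eqref{eq:critical}. Let $U^{(i)}$ be homogeneous modules on $\Lambda$, and let $a_i$ be integers such that $\sum a_i\T(U^{(i)})=0$ for all $t,v\in\Lambda$. Then $\sum a_i\operatorname{rank}U^{(i)}=0$.
\end{prop}

\begin{proof}
Case (E) is treated in Appendix \ref{app:calc}. In case (D), the class $c$ pairs to zero with all vertical classes. So $c\circ c=0$ and $c\circ h=2\,\pt$. In any module, $U_c$ and $U_{\pt}$ are therefore nilpotent, and their traces vanish identically.

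Take $v=h$ and $t=yh$. The degree two part of $h\circ h$ lies in $\Lambda$ and in the span of the $l_i$ and $l_i'$, so it is a multiple of $c$. Thus
\[
v_2=h^2+\nu'e^yc+4\nu e^{2y},\qquad \nu=\chi(c)q^{\omega(c)}\neq0,
\]
with $\nu'$ independent of $y$. It follows that
\[
\tr U_{vv_3}=0,\qquad \tr U_{v_4}=16\nu e^{2y}\operatorname{rank}U .
\]
Homogeneity gives $U_{hh}=U_h$ at this point, so $\tr U_{hh}^2=\tr U_{v_2}=4\nu e^{2y}\operatorname{rank}U$. Hence $\T(U)=-8\nu e^{2y}\operatorname{rank}U$.
\end{proof}

\begin{thm}\label{thm:one}
Let $W$ be a Stein filling of $Y$ with $b_2(W)=0$. For any $\theta$ as in Section \ref{sub:setting},
\[
e(W)=e(F)+2N .
\]
\end{thm}

\begin{proof}
The lattice $K$ contains a finite index subgroup of $R_X$ and all the remaining simple roots. So $K_\C=R_\C$ and $K^\perp=R^\perp$. Choose $\chi$ extending $e^{2\pi i\theta}$ on $R/K$. Then $\chi(\beta)=1$ exactly for the $N_0$ curves with $\beta\in\Phi_\theta$. Condition \eqref{eq:critical} follows from \eqref{eq:restrict} and \eqref{eq:vanish}, since $r(R^\perp)=\Lambda$. Because $r$ is a linear homomorphism, a module on $\Lambda$ pulls back to a module on $R^\perp$, and $\T$ commutes with this pull-back.

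\smallskip
\emph{Step 1: the module $H^3(M_W)$.} By Lemma \ref{lem:top}(i), the kernel of $r$ is spanned by $f$, the $E_j$, $H_2(S)$, the $\rho_j$ and the point class. Each of these is dual to a cycle in a fiber contained in $C$. Such a fiber is either a smooth rational surface, or the union of one with some $E_j$ along a rational curve. It has no third cohomology, so any class in $H^3(M_W)$ is dual to a cycle disjoint from it.

Vertical curves meeting the fiber stay in it. Hence the vertical invariants with an odd insertion and an insertion from $\ker r$ vanish. So $H^3(M_W)$ is pulled back from a module on $\Lambda$. This module is homogeneous by the dimension axiom.

\smallskip
\emph{Step 2: the modules $u^\beta$.} Let $\beta\in\Phi_\theta$ and put $z=t\cdot\beta$. The reflection in $\beta$ is a monodromy transformation of $S$, and it preserves $\chi$ and $\omega$. So it preserves $\F^S$, and $\F^S_\beta$ vanishes along $z=0$. By \eqref{eq:restrict},
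\begin{equation}\label{eq:zu}
(\F_0')_\beta=z\,u^\beta\quad\text{on }H^{\ev}(M'),
\end{equation}
where $u^\beta$ is a regular function of $r(t)$. On $\Lambda$ we get $\F^S_{\beta\alpha}=(\beta,\alpha)\,u^\beta$ for all $\alpha\in R$. Thus $\C\beta$ is a submodule of $R_\C$, and $u^\beta|_\Lambda$ is a homogeneous module of rank one.

\smallskip
We now fix $v\in R^\perp$ and let $t$ tend to a point of $R^\perp$ in the relation \eqref{eq:Getzler} for $M'$. The derivative $\partial_v$ kills every function of $t\cdot\beta$. So the vectors $v_2$, $v_3$, $v_4$, $\tilde v$, $v\circ v_2$ and $v\circ v_3$ depend only on $\cP_0$. By \eqref{eq:vanish}, their limits lie in $R^\perp$ and project to the corresponding vectors for $M_W$. In particular, $\E(\cP_1)$ tends to $\E(\F^W_1)$.

\smallskip
\emph{Step 3: the genus zero terms.} The Hessian of a function of $t\cdot\beta$ is traceless, because $(\beta,\beta)=0$ on $M'$. It is also killed by $\partial_v$. So only $\cP_0$ contributes to $\T(H^{\ev}(M'))$.

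By \eqref{eq:vanish}, the limiting operators preserve the filtration $R_\C\subset R^\perp\subset H^{\ev}(M')$. On $R_\C$ they are the operators of the module $R_\C$, by \eqref{eq:restrict}. On the middle quotient they are those of $H^{\ev}(M_W)$. On the last quotient they are the transposes of those on $R_\C$. Hence
\[
\T(H^{\ev}(M'))\longrightarrow\T(H^{\ev}(M_W))+2\,\T(R_\C).
\]

\smallskip
\emph{Step 4: the logarithmic terms.} Put $\psi(z)=-\frac1{12}\log(1-\chi(\beta)e^z)$, with $z=t\cdot\beta$. Then
\[
\E(\psi)=3\psi''\,(v_2,\beta)^2-\psi'\,(\tilde v,\beta)+2\psi'\,(v\circ v_3,\beta).
\]
If $\chi(\beta)\ne1$, then $\psi$ is regular at $z=0$ and the three pairings tend to zero. So $\E(\psi)\to0$.

If $\chi(\beta)=1$, write $u=u^\beta$. From \eqref{eq:zu} we get $(v_2,\beta)=zu_{vv}$ and $(v_3,\beta)=zu_{vvv}$, and then
\[
(\tilde v,\beta)=z\,(u_{vvv_2}+u_{vv}^2),\qquad (v\circ v_3,\beta)=z\,(u_{vv_3}+u_vu_{vvv}).
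\]
Since $z\psi'\to-\frac1{12}$ and $z^2\psi''\to\frac1{12}$, it follows that
\[
12\,\E(\psi)\longrightarrow4u_{vv}^2+u_{vvv_2}-2u_{vv_3}-2u_vu_{vvv}.
\]
On $R^\perp$ we have the module equation $u_{v_2}=u_v^2$. Differentiating it twice along $v$ gives
\[
u_{vvv_2}+2u_{vv_3}+u_{v_4}=2u_{vv}^2+2u_vu_{vvv}.
\]
So the limit equals $6u_{vv}^2-4u_{vv_3}-u_{v_4}=-\T(u)$.

\smallskip
\emph{Step 5: conclusion.} Subtract the relation \eqref{eq:Getzler} for $M_W$ from the limit of the relation for $M'$. This gives
\[
\T(H^3(M_W))+2\,\T(R_\C)-2\sum_{\beta\in\Phi_\theta}\T(u^\beta)=0,
\]
where the sum has $N_0$ terms. By Proposition \ref{prop:rank}, $b_3(M_W)=2N_0-2m$. By Lemma \ref{lem:top}, we then have
\[
e(M_W)=e(M')-2m-b_3(M_W)=e(M')-2N_0 .
\]
Smoothing all $N+N_0$ nodes of $X_1$ topologically gives $C\cup F$. Passing from the smoothing of a node to its small resolution adds $2$ to the Euler characteristic. So $e(M')=e(C)+e(F)+2N+2N_0$. Since $e(M_W)=e(C)+e(W)$, the theorem follows.
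\end{proof}

\section{Applications to contact topology}\label{sec:app}

\subsection{Uniqueness of Stein fillings}

\begin{thm}\label{thm:unique}
Every Stein filling $W$ of $Y$ is diffeomorphic to $F$.
\end{thm}

\begin{proof}
First take $\theta$ small and generic. Since $W$ has no exceptional curves, Theorem \ref{thm:zero} gives $N=0$. By \eqref{eq:N}, $\theta$ vanishes on $\Phi_X$, whose image generates $H_2(W)$. Hence $b_2(W)=0$.

Next take $\theta=0$. Then $N=0$, and Theorem \ref{thm:one} gives $e(W)=e(F)$.

Suppose that $H_2(W)\ne0$. Choose a nontrivial character of this finite group, and write its pull-back to $R_X$ as $e^{2\pi i\theta}$. Then $\theta$ is integral on $K_X$ but not on all of $\Phi_X$, so $N>0$ by \eqref{eq:N}. Theorem \ref{thm:one} now gives $e(W)>e(F)$, a contradiction.

Thus $W$ is simply connected, and its reduced homology is free of rank $\mu$ and concentrated in degree three. Its boundary is simply connected as well. By Smale's theorem, $W$ is obtained from the six-ball by attaching $\mu$ handles of index three, and the same holds for $F$. Since $\pi_2(SO(3))=0$, such a handlebody is determined up to diffeomorphism by its intersection form \cite{Wall}. By the Frobenius normal form, an integral skew-symmetric form on $\Z^\mu$ is determined by its cokernel. For both $W$ and $F$ this cokernel is $H_2(Y)$.
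\end{proof}

Corollary \ref{corA} follows, since Milnor fibers are Stein fillings.

\subsection{Detecting small resolutions}

\begin{thm}\label{thm:small}
A contactomorphism between the links of two isolated cDV singularities $X$ and $X'$ carries $\B(X)$ to $\B(X')$. In this situation, the small $\Q$-factorializations of $X$ and $X'$ have the same number of exceptional curves and the same total Milnor number. In particular, one is smooth if and only if the other is.
\end{thm}

\begin{proof}
Let $W$ be any nodal model of $X'$, and take $\theta$ small and generic. Since $H_2(Y;\Q)=H_2(W;\Q)$, we have $\Phi_X\cap\Phi_\theta=\Phi_X^0$. Near the image of $o$, the space $\fh/G_\theta$ is therefore the product of $\fh_X/G_X^0$ with a smooth factor. So, for small $s>0$, the near nodes of $X_s$ are the nodes underlying a nodal model of $X$. Theorem \ref{thm:zero} gives $\B(X)=\B(X')$.

The two singularities have the same $\ell=b_2(Y)$. They have the same $\mu$ by Corollary \ref{corA}. The remaining claims follow from \eqref{eq:defect}.
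\end{proof}

\appendix

\section{Index positivity and the comparison lemmas}\label{app:index}

We use the standard locality property of the invariants. Suppose that two closed symplectic manifolds carry tame almost complex structures which agree on a common open set $O$ containing the constraints. Suppose also that the stable maps being counted on the two sides are the same, and that they all lie in $O$. Then the two counts agree. Indeed, by Gromov compactness the solutions of the slightly perturbed equations of \cite{RT} also lie in $O$, and the perturbations can be chosen generic and equal there.

We represent $\gamma$ by disjoint points and embedded surfaces. Give each surface weight $1$ and each point weight $2$. In dimension six, and in any genus, the invariant vanishes unless the total weight is $c_1(A)$. We therefore assume this equality.

\begin{proof}[Proof of Lemma \ref{lem:neck}]
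By Mayer--Vietoris, a class in $H_2(C)$ whose image in $H_2(M_i)$ comes from $H_2(W_i)$ is itself in the image of $H_2(\partial C)$. Both $\omega$ and $c_1$ vanish on such classes. In particular, all classes $A'$ in the sum have the same area and Chern number as $A$, and none of them comes from $H_2(W_i)$.

The singularities are terminal. By \cite[Theorem 1.1]{McLean}, $\partial C$ has a contact form all of whose closed Reeb orbits have positive lower SFT index. In dimension five, this is the Conley--Zehnder index minus half the nullity, and it is lower semicontinuous under perturbation \cite{McLean}. The area $\omega(A)$ bounds the periods of the orbits which can occur in neck-stretching. After a small perturbation, all orbits within this bound are nondegenerate and have $\mu_{CZ}>0$.

Realize this contact form on a hypersurface in the inserted piece of the symplectization. On the completed cap, choose an almost complex structure which is cylindrical on the negative end and generic on $C$. Extend it over each $W_i$, and stretch the neck. We claim that, for a long enough neck, none of the stable maps being counted meets $W_i$. The lemma then follows from locality.

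Suppose otherwise. By \cite{BEHWZ} we obtain a holomorphic building with a nonempty lower part. Its top level is nonconstant by the first paragraph, and it has at least one negative puncture because the building is connected. Cap off the asymptotic orbits by discs in $\partial C$. By the first paragraph again, the capped top level has Chern number $c_1(A)$.

The nonconstant components of the top level cover distinct simple curves $C_j$, with multiplicities $m_j\ge1$. Let $d_j$ be the Chern number of the capped curve $C_j$, so that $c_1(A)=\sum m_jd_j$. Assign each constraint to one of the $C_j$ which meets it, and let $k_j$ be the total weight assigned to $C_j$. Each $C_j$ enters $C$, by Stokes' theorem, so transversality holds for it. In dimension six the index does not depend on the genus, and we obtain
\[
2d_j-\sum_{\text{ends of }C_j}\mu_{CZ}\ \ge\ 2k_j .
\]
Thus $d_j\ge k_j\ge0$, and the first inequality is strict whenever $C_j$ has a puncture. Hence $c_1(A)=\sum m_jd_j>\sum k_j=c_1(A)$, a contradiction.
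\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:blow}]
Choose a tame $J$ on $M$ which is the given complex structure in small neighborhoods of the $(-1,-1)$-curves, and is generic elsewhere. These neighborhoods contain no other compact curves. So all other simple curves are regular, and meeting one of the $(-1,-1)$-curves is a transverse condition of weight $1$ on them.

A constrained stable map in class $A$ covers at least one such simple curve. Denote these curves by $C_j$, and define $m_j$, $d_j$ and $k_j$ as above. The $(-1,-1)$-curves have Chern number zero and miss the constraints. If the stable map met one of them, then so would some $C_j$, by connectedness. This would give $c_1(A)=\sum m_jd_j\ge\sum k_j+1$, which is impossible.

The structure $J$ lifts to a tame structure on $\hat M$. Every constrained stable map to $\hat M$ in class $A$ projects to one in $M$, so it avoids the exceptional divisors. The two moduli spaces therefore coincide, and locality applies.
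\end{proof}

\section{An explicit calculation for the del Pezzo surface}\label{app:calc}

We prove Proposition \ref{prop:rank} in case (E). Here $\Lambda$ has basis $1,h,\pt$, with $h^2=\pt$, and coordinates $t_0,y,p$. We absorb the factor $\chi(h)q^{\omega(h)}$ into $e^y$. The quantum part of $\F^S|_\Lambda$ and a homogeneous module then take the form
\[
\Psi=\sum_{d\ge1}n_d\,e^{dy}\frac{p^{d-1}}{(d-1)!},\qquad U=t_0+\sum_{d\ge1}u_d\,e^{dy}\frac{p^{d-1}}{(d-1)!}.
\]
Here $n_d=\sum_{\alpha\in R}n_{dh+\alpha}\,\chi(\alpha)$, where $n_{dh+\alpha}$ counts rational curves through $d-1$ points.

Put $\tau_0=\sum a_i\operatorname{rank}U^{(i)}$ and $\tau_d=\sum a_i\tr u_d^{(i)}$. Suppose for a contradiction that $\tau_0\neq0$. Dividing the $a_i$ by $\tau_0$, we may assume that $\tau_0=1$.

\smallskip
\emph{Step 1: the module equations.} For $a,b\in\{h,\pt\}$ we have $a\circ b=a\cup b+\Psi_{aby}h+\Psi_{abp}$. Hence
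\[
U_y^2=U_p+\Psi_{yyy}U_y+\Psi_{yyp},\quad U_yU_p=\Psi_{yyp}U_y+\Psi_{ypp},\quad U_p^2=\Psi_{ypp}U_y+\Psi_{ppp}.
\]
The constant terms in $p$ of these three equations, and the linear terms of the first two, give
\begin{equation}\label{eq:u}
\begin{gathered}
u_1^2=u_2+n_1u_1+4n_2,\qquad u_1u_2=4n_2u_1+3n_3,\qquad u_2^2=3n_3u_1+n_4,\\
u_3=8n_2u_1-2n_1u_2+3n_3,\qquad u_1u_3=8n_2u_2+3n_3u_1+2n_4 .
\end{gathered}
\end{equation}
Associativity reads $\Psi_{ppp}=\Psi_{yyp}^2-\Psi_{yyy}\Psi_{ypp}$, so $n_4=16n_2^2-3n_1n_3$.

\smallskip
\emph{Step 2: the hypothesis forces $n_2=n_3=0$.} For $v=h+\epsilon\,\pt$, the quantity $\T(U)$ is the trace of
\[
4\Psi_{vvvy}U_{vy}+\Psi_{vvvvy}U_y+\Psi_{vvvvp}-6U_{vv}^2 .
\]
At $y=0$, the coefficients of $1$, $p$, $\epsilon$, $\epsilon^2$ and $p^2/2$ in this expression are
\begin{align*}
&5n_1u_1+16n_2-6u_1^2,\\
&18n_1u_2+96n_2u_1+81n_3-48u_1u_2,\\
&8n_1u_2+160n_2u_1+108n_3-48u_1u_2,\\
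&192n_2u_2+270n_3u_1+96n_4-96u_2^2-12u_1u_3,\\
&39n_1u_3+640n_2u_2+567n_3u_1+256n_4-192u_2^2-108u_1u_3 .
\end{align*}
We eliminate the products using \eqref{eq:u} and take traces. The hypothesis gives
\begin{align}
n_1\tau_1+6\tau_2+8n_2&=0,\label{e1}\\
18n_1\tau_2-96n_2\tau_1-63n_3&=0,\label{e2}\\
8n_1\tau_2-32n_2\tau_1-36n_3&=0,\label{e3}\\
96n_2\tau_2-54n_3\tau_1-24n_4&=0,\label{e4}\\
39n_1\tau_3-224n_2\tau_2-333n_3\tau_1-152n_4&=0.\label{e5}
\end{align}
From \eqref{e2} and \eqref{e3} we get $n_2\tau_1=\frac34n_3$ and $n_1\tau_2=\frac{15}2n_3$. So $\tau_3=-6n_3$ by \eqref{eq:u}. Multiplying \eqref{e1} by $n_2$ gives $n_2\tau_2=-\frac18n_1n_3-\frac43n_2^2$.

Put $\delta=15n_1n_3-128n_2^2$. Then \eqref{e4} and \eqref{e5} become
\[
54\,n_3\tau_1=4\delta,\qquad 333\,n_3\tau_1=\tfrac{50}3\,\delta .
\]
These equations are independent, so $n_3\tau_1=\delta=0$. Then $n_3^2=\frac43n_2n_3\tau_1=0$, and $\delta=0$ gives $n_2=0$. Hence $n_4=0$ as well.

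\smallskip
\emph{Step 3: no unitary character has $n_2=n_3=0$.} The nonzero invariants of $S$ in degrees one and two are as follows \cite{GoP}.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$|\alpha|^2$ & $0$ & $2$ & $4$\\
\hline
$n_{h+\alpha}$ & $12$ & $1$ & $0$\\
$n_{2h+\alpha}$ & $90$ & $12$ & $1$\\
\hline
\end{tabular}
\end{center}
Let $O_j$ be the sum of $\chi(\alpha)$ over the $\alpha\in R$ with $|\alpha|^2=j$. Then
\[
n_1=12+O_2,\qquad n_2=90+12O_2+O_4 .
\]
On the module $R_\C$, we have $u_d(\alpha')=\sum_\alpha n_{dh+\alpha}\,\chi(\alpha)\,(\alpha\cdot\alpha')\,\alpha$. So
\[
\tr u_1=-2O_2,\qquad \tr u_2=-24O_2-4O_4 .
\]
By \eqref{eq:u} and Step 2, $u_2^2=0$. Thus $\tr u_2=0$ and $O_4=-6O_2$. Now $n_2=0$ gives $O_2=-15$, so $n_1=-3$ and $\tr u_1=30$. The first equation of \eqref{eq:u} then gives $\tr u_1^2=-90$.

On the other hand, $\chi(-\alpha)=\overline{\chi(\alpha)}$, so $u_1$ is a real symmetric operator on the Euclidean space $R_\R$. Hence $\tr u_1^2\ge0$. This contradiction completes the proof of Proposition \ref{prop:rank}. \qed

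\end{document}
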